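\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\lw}{{\textstyle\bigwedge}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title[Spinor complexes and the Fr\"oberg lower bound]
{Spinor complexes and the Fr\"oberg lower bound for quadrics}
\author{Claude}
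\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the quotient of a polynomial ring in $n$ variables by $r>n$
quadrics, over any field, is non-zero in every degree up to
$\frac12(\sqrt r-\sqrt{r-n})^2$. When $r/n$ tends to a constant greater than
$1$, this is the asymptotic value predicted by Fr\"oberg's conjecture and used
to estimate the cost of solving quadratic systems. We also prove the weak
Fr\"oberg conjecture for quadrics asymptotically, with an explicit error term.
The method is to deform the Koszul complex of the quadrics to a complex with
coefficients in a spinor module, whose homology is given by Kostant's theorem.
For forms of arbitrary degree, we obtain the predicted bound on the top degree
up to an additive error of $n$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the smallest Hilbert function that is compatible with a
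given list of degrees of relations. We begin by recalling the problem. Let
$S=k[x_1,\dots,x_n]$, let $I$ be an ideal generated by forms of positive degrees
$d_1,\dots,d_r$, and put
\[
h_j=\dim_k (S/I)_j, \qquad
F(t)=\sum_{j\ge0}F_jt^j=\frac{(1-t^{d_1})\cdots(1-t^{d_r})}{(1-t)^n}.
\]
Let $j_0$ be the first index with $F_{j_0}\le0$. Fr\"oberg \cite{froberg}
conjectured that for general forms, $h_j=F_j$ for $j<j_0$ and $h_{j_0}=0$. One
half of this says that \emph{every} such ideal satisfies $h_j\ge F_j$ for
$j<j_0$. This half is known as the weak Fr\"oberg conjecture \cite{iarrobino}.
Fr\"oberg proved the inequality in the lexicographic sense, which controls only
the first degree in which the two sequences differ. In particular, it does not
prevent $S/I$ from vanishing long before degree $j_0$.

The first degree in which $S/I$ vanishes is called the degree of regularity in
the literature on polynomial system solving, where the cost of Gr\"obner basis
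and linearization methods is estimated by assuming that it equals $j_0$.
Bardet, Faug\`ere, Salvy and Yang \cite{bfsy} determined the asymptotics of
$j_0$. Put
\begin{equation}\label{eq:tau}
\tau=\sup_{0<t<1}\frac{tF'(t)}{F(t)}.
\end{equation}
For $r>n$ quadrics, one finds
\[
\tau=\tfrac12\bigl(\sqrt r-\sqrt{r-n}\bigr)^2,
\]
and if $r=\lfloor\alpha n\rfloor$ with $\alpha>1$ fixed, then
$j_0=\tau+O(n^{1/3})$. For example, $2n$ quadrics should not be able to generate
a power of the maximal ideal below degree about $0.0858\,n$. Diem \cite{diem}
derived lower bounds of this kind from Fr\"oberg's conjecture. His unconditional
bound has order $n/\sqrt{r-n}$, which is only of order $\sqrt n$ in this range.

Our first result shows that the predicted lower bound holds for every system of
quadrics.

\begin{theorem}\label{thm:reg}
Let $k$ be any field, and suppose that $I$ is generated by $r>n$ quadrics. If
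$(S/I)_j=0$ for all $j>D$, then
\[
D\ge\tfrac12\bigl(\sqrt r-\sqrt{r-n}\bigr)^2.
\]
\end{theorem}

We deduce this from an asymptotic form of the weak Fr\"oberg conjecture.

\begin{theorem}\label{thm:hilb}
Let $k$ be any field, and suppose that $I$ is generated by $r>n$ quadrics. For
an integer $0\le j<\tau$, put
\[
N=2r-n,\qquad \Gamma=\tfrac14n^2-j(N-j),\qquad
\epsilon=N^2\exp(-\Gamma^2/N^3).
\]
If $\epsilon<1$, then $F_j>0$ and $h_j\ge(1-\epsilon^2)F_j$.
\end{theorem}

Here $\Gamma>0$, since $\tau$ is the smaller root of $4j(N-j)=n^2$. For
$r=\lfloor\alpha n\rfloor$, the theorem gives $h_j\ge(1-o(1))F_j$ for all
$j\le j_0-C\sqrt{n\log n}$, and the exact inequality $h_j\ge F_j$ for
$j\le\delta n$, where $C$ and $\delta>0$ depend only on $\alpha$
(Corollary~\ref{cor:range}). For other degrees we have a slightly weaker
statement.

\begin{theorem}\label{thm:general}
Let $k$ be any field, let $d_1,\dots,d_r$ be arbitrary, and define $\tau$ by
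\eqref{eq:tau}. If $(S/I)_j=0$ for all $j>D$, then $D\ge\tau-n$.
\end{theorem}

For $\lfloor\alpha n\rfloor$ forms of degree $d$, the ratio $\tau/n$ grows
linearly with $d$, so the relative loss is $O(1/d)$. We do not prove the weak
Fr\"oberg conjecture in its exact form in all degrees, and we prove no upper
bound for the Hilbert function of general forms.

The idea for quadrics comes from the work of Sam and Snowden \cite{spin}. They
tensor a polynomial ring with a spinor module, let the nilpotent half of a
Howe dual Lie (super)algebra act through Clifford multiplication, and calculate
the homology of this action. We use spinor modules twice. First, Clifford
multiplication provides square roots of the quadrics. This turns $S/I$ into the
cokernel of $r-n$ commuting matrices of linear forms over
$\bC[z_1,\dots,z_r]/(z_1^2,\dots,z_r^2)$. Any two such sequences of matrices can
be joined by a line, once their sizes are matched by a tensor product
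(\S\ref{sec:clifford}). Second, there is one sequence, acting on a spinor
module, whose Koszul complex computes the cohomology of a nilpotent Lie algebra.
Kostant's theorem gives all of its homology, and the dimensions are the
coefficients of a Hankel determinant (\S\ref{sec:spinor}). We estimate this
determinant in \S\ref{sec:estimates}. Theorem~\ref{thm:general} is proved by a
separate argument with the Frobenius map in \S\ref{sec:general}.

Fr\"oberg's conjecture is known for $r\le n+1$ in characteristic~$0$ by
Stanley's theorem \cite{stanley}, for $n\le3$ \cite{froberg,anick}, in the first
degree past the generators \cite{hl}, and in certain ranges with many generators
\cite{nenashev}; see \cite{ky,wang} for recent work on particular cases. Several
of our tools have earlier sources. Clifford modules were used to factor quadrics
in \cite{beh}. Commuting linear forms with noncommutative coefficients, which
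turn a regular sequence into pure powers, are the basis of OpenAI's proof of the
Eisenbud--Green--Harris conjecture in characteristic~$0$ \cite{openai};
Proposition~\ref{prop:transfer} uses the elementary quadratic case of that idea.
The weights in \S\ref{sec:spinor} are a variant of the Krawtchouk ensemble,
whose relation to the exterior algebra of a matrix space is familiar from
\cite{johansson}. The variation of the exponents of generators in
\S\ref{sec:general} is a device from Hilbert--Kunz theory, as in \cite{mt}.

\subsection{Background and notation}

In \S\S\ref{sec:clifford}--\ref{sec:estimates}, all generators are quadrics,
$r>n\ge1$, and
\[
s=r-n,\qquad N=r+s,\qquad F(t)=(1+t)^r(1-t)^s,\qquad
\tau=\tfrac12N-\sqrt{rs}.
\]
We write $H_M(t)$ for the Hilbert series of a graded module $M$. For a finite
set $X$ of integers, $V(X)$ denotes the product of $|x-x'|$ over its
two-element subsets.

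The codimension of $I_j$ in $S_j$ is the corank of a matrix whose entries are
integer polynomials in the coefficients of the generators. Its rank over any
field is at most its generic rank over $\bQ$. So, in proving lower bounds for
$h_j$, we may assume that $k=\bC$ and that the generators are general.

\section{Clifford modules}\label{sec:clifford}

\subsection{Basic definitions}

Put $E=\bC[z_1,\dots,z_r]/(z_1^2,\dots,z_r^2)$. Let $U$ be a non-zero
finite-dimensional vector space, placed in degree~$0$. A {\bf linear sequence}
on $U$ is a tuple $L=(L_1,\dots,L_s)$ of pairwise commuting elements of
$E_1\otimes\End(U)$. Equivalently, the $L_a$ are commuting $E$-linear
endomorphisms of $E\otimes U$ of degree~$1$. The Koszul complex of $L$ has terms
\[
K_i(L)=E\otimes U\otimes\lw^i\bC^s,
\]
where $\lw^i\bC^s$ has internal degree $i$. We normalize the dimensions of its
homology by
\[
b_{i,j}(L)=\frac{\dim\rH_i(K(L))_j}{\dim U}.
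\]
Since $H_E(t)=(1+t)^r$, taking Euler characteristics gives
\begin{equation}\label{eq:euler}
\sum_i(-1)^ib_{i,j}(L)=F_j.
\end{equation}

\subsection{Comparison}

\begin{proposition}\label{prop:compare}
For any two linear sequences $L$ and $L'$, and any $j$, we have
\[
b_{0,j}(L)\ge b_{0,j}(L')-b_{1,j}(L').
\]
\end{proposition}

\begin{proof}
Let $U$ and $U'$ be the two coefficient spaces. We may regard both sequences as
sequences on $U\otimes U'$, which does not change the numbers $b_{i,j}$. As $E$
is commutative, every $L_a$ commutes with every $L'_b$. So $\lambda L+\mu L'$ is
a linear sequence for all $\lambda,\mu\in\bC$. Let $L''$ be a general member of
this family.

Write $d_i\colon K_i\to K_{i-1}$ for the Koszul differentials in internal degree
$j$. Then
\[
\dim\rH_0=\dim K_0-\rank d_1,\qquad
\dim\rH_0-\dim\rH_1=\dim K_0-\dim K_1+\rank d_2.
\]
Both ranks take their largest values at $L''$. Hence
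\[
b_{0,j}(L)\ge b_{0,j}(L'')\ge b_{0,j}(L'')-b_{1,j}(L'')
\ge b_{0,j}(L')-b_{1,j}(L'). \qedhere
\]
\end{proof}

\subsection{Square roots of quadrics}

\begin{proposition}\label{prop:transfer}
Suppose that $I$ is generated by $r$ general quadrics over $\bC$. There is a
linear sequence $L$ such that $b_{0,j}(L)=h_j$ for all $j$.
\end{proposition}

\begin{proof}
Put $P=S[y_1,\dots,y_s]$, a polynomial ring in $r$ variables, and choose general
quadrics $q_1,\dots,q_r\in P$. They form a regular sequence, and their images in
$S=P/(y_1,\dots,y_s)$ are general quadrics, which we take as the generators of
$I$.

Let $\Delta_i$ be a spinor module for the Clifford algebra of the quadratic form
$q_i$. Clifford multiplication is an element $Z_i\in P_1\otimes\End(\Delta_i)$
with $Z_i^2=q_i$. Put $\Delta=\Delta_1\otimes\cdots\otimes\Delta_r$. The $Z_i$
are commuting $P$-linear endomorphisms of $P\otimes\Delta$, so they make it a
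graded module over $\bC[z_1,\dots,z_r]$.

The sequence $Z_1^2,\dots,Z_r^2$ is regular on $P\otimes\Delta$, and therefore
so is $Z_1,\dots,Z_r$. The quotient by the $Z_i$ thus has Hilbert series
$(1-t)^rH_P(t)\dim\Delta=\dim\Delta$. It follows that the map
\[
\bC[z_1,\dots,z_r]\otimes\Delta\to P\otimes\Delta
\]
is surjective. The two sides have the same Hilbert series, so it is an
isomorphism. Reducing modulo $z_i^2=q_i$, we get an isomorphism of graded
$E$-modules
\[
E\otimes\Delta\cong P/(q_1,\dots,q_r)\otimes\Delta.
\]
Multiplication by $y_1,\dots,y_s$ gives commuting $E$-linear endomorphisms of
degree~$1$. They form a linear sequence on $\Delta$, whose zeroth Koszul
homology is $S/I\otimes\Delta$.
\end{proof}

\section{The spinor complex}\label{sec:spinor}

\subsection{Basic definitions}

Let $A$ have basis $e_1,\dots,e_r$, and let $B$ have basis $f_1,\dots,f_s$. Put
\[
\fn=\Hom(B,A)\subset\mathfrak{gl}(A\oplus B).
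\]
This is the abelian nilpotent radical of a parabolic subalgebra with Levi group
$\GL(A)\times\GL(B)$. It has a basis consisting of the elementary maps
$f_a\mapsto e_i$. Let $\xi_{ia}$ be the dual basis of $\fn^*=A^*\otimes B$.

Let $U_i$ be the exterior algebra on $\xi_{i1},\dots,\xi_{is}$, and put
$U=U_1\otimes\cdots\otimes U_r$. As a vector space, this is $\lw^\bullet\fn^*$,
the spinor module of the quadratic space $\fn\oplus\fn^*$. Let
$g_{ia}\in\End(U)$ act on the $i$th factor by right multiplication by
$\xi_{ia}$, and on the other factors by the identity. Define
\[
L^{\rm sp}_a=\sum_{i=1}^r z_i\otimes g_{ia}\qquad(1\le a\le s).
\]
These elements commute, because $z_i^2=0$ and $g_{ia}$ commutes with $g_{i'b}$
for $i\ne i'$. We call $K(L^{\rm sp})$ the {\bf spinor complex}.

\begin{lemma}\label{lem:ce}
The homology of $K(L^{\rm sp})$ in internal degree $j$ is the Lie algebra
cohomology $\rH^\bullet(\fn;\lw^j(A\oplus B))$. Homological degree $i$
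corresponds to the classes represented in
$\lw^\bullet\fn^*\otimes\lw^{j-i}A\otimes\lw^iB$.
\end{lemma}

\begin{proof}
Identify the Chevalley--Eilenberg complex of $\lw^\bullet(A\oplus B)$ with the
exterior algebra on $\fn^*\oplus A\oplus B$. Let $\iota_a$ be the contraction
dual to $f_a$. The elementary map $f_a\mapsto e_i$ acts by the even operator
$e_i\iota_a$. As $\fn$ is abelian, the differential is
\[
d=\sum_{a=1}^s\ell_a\iota_a,\qquad
\ell_a=\sum_{i=1}^r\xi_{ia}e_i\in W:=\lw^\bullet(\fn^*\oplus A).
\]
For homogeneous $w\in W$ and $\eta\in\lw^\bullet B$, this gives
$d(w\eta)=(-1)^{|w|}\sum_a(\ell_aw)(\iota_a\eta)$. The $\ell_a$ are even, so the
sign is constant on each of the two subcomplexes determined by the parity of
$w$. Hence the homology is the Koszul homology of $\ell_1,\dots,\ell_s$ on $W$.

Ordered multiplication identifies $W$ with $\bigotimes_i(U_i\oplus U_ie_i)$, and
so with $E\otimes U$, where $z_i$ acts on the $i$th factor by right
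multiplication by $e_i$. The element $\xi_{ia}e_i$ is central in $W$.
Multiplication by it therefore acts only on the $i$th factor, and it equals
$z_i\otimes g_{ia}$. Thus $\ell_a$ acts by $L^{\rm sp}_a$.
\end{proof}

\subsection{Homology}

We use Kostant's theorem \cite{kostant} in the following form. Let $V_\lambda$
be the irreducible representation of $\GL(A\oplus B)=\GL_N$ with highest weight
$\lambda$, and put $\rho=(N-1,\dots,1,0)$. Then $\rH^p(\fn;V_\lambda)$ is the
direct sum of the irreducible $\GL(A)\times\GL(B)$-modules with highest weights
$\sigma(\lambda+\rho)-\rho$. Here $\sigma$ runs over the permutations of length
$p$ for which $\sigma(\lambda+\rho)$ is decreasing in its first $r$ entries and
in its last $s$ entries.

Let $\cP$ be the space of real polynomials in one variable of degree less than
$s$, and put $w(x)=2^{-N}\binom Nx$. For an integer $0\le j\le N$, define two
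positive semidefinite quadratic forms on $\cP$:
\[
Q^+(p)=\sum_{j<x\le N}w(x)(x-j)p(x)^2,\qquad
Q^-(p)=\sum_{0\le x<j}w(x)(j-x)p(x)^2.
\]
We identify them with their matrices in the basis $1,x,\dots,x^{s-1}$.

\begin{theorem}\label{thm:homology}
There is a constant $c=c(r,s,j)>0$ such that
\[
\sum_ib_{i,j}(L^{\rm sp})\,z^i=c\cdot\det(Q^++zQ^-).
\]
\end{theorem}

\begin{proof}
We apply Kostant's theorem with $\lambda=(1^j,0^{N-j})$. The entries of
$\lambda+\rho$ form the set $\{0,\dots,N\}\setminus\{N-j\}$. A permutation
$\sigma$ as above is determined by the set $Y$ of the last $s$ entries of
$\sigma(\lambda+\rho)$, and $Y$ can be any $s$-element subset.

We first find the homological degree $i$ of the summand indexed by $Y$. The
scalar matrices in $\GL(B)$ act on
$\lw^p\fn^*\otimes\lw^{j-i}A\otimes\lw^iB$ with weight $p+i$. They act on our
summand with weight $\sum_{y\in Y}y-\binom s2$. The length $p$ of $\sigma$
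counts the pairs of entries $y>y'$ with $y\in Y$ and $y'\notin Y$. The number of
entries below $y$ is $y$ if $y<N-j$, and is $y-1$ otherwise. Therefore
\[
p=\sum_{y\in Y}y-\#\{y\in Y\mid y>N-j\}-\binom s2,
\]
and so $i=\#\{y\in Y\mid y>N-j\}$. Put $\Omega=\{0,\dots,N\}\setminus\{j\}$ and
$X=\{N-y\mid y\in Y\}\subset\Omega$. Then $i=\#\{x\in X\mid x<j\}$.

By the Weyl dimension formula, the dimension of the summand is
$V(X)V(\Omega\setminus X)$ times a positive constant that does not depend on
$X$. For $x\in\Omega$, we have
\[
\prod_{x'\in\Omega\setminus\{x\}}|x-x'|=\frac{x!\,(N-x)!}{|x-j|}.
\]
The product of these numbers over $x\in X$ is
$V(\Omega)V(X)/V(\Omega\setminus X)$. Hence
\[
V(X)V(\Omega\setminus X)=V(\Omega)\,V(X)^2\prod_{x\in X}\frac{|x-j|}{x!\,(N-x)!}.
\]
By Lemma~\ref{lem:ce}, the left side of the theorem is thus a positive multiple
of
\[
\sum_{X\subset\Omega,\ |X|=s}z^{\#\{x\in X\mid x<j\}}\,V(X)^2
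\prod_{x\in X}w(x)|x-j|.
\]
This is the Cauchy--Binet expansion of $\det(Q^++zQ^-)$.
\end{proof}

\begin{example}
Take $r=3$ and $s=j=1$. Then $Q^+=17/16$ and $Q^-=1/16$. The complex is the map
$U\to U^3$, where $\dim U=8$, and its kernel is spanned by the top exterior
product. So $b_{0,1}=17/8$ and $b_{1,1}=1/8$, as the theorem requires.
\end{example}

\begin{corollary}\label{cor:trace}
Suppose that $Q^+$ is positive definite and that
$\theta=\tr((Q^+)^{-1}Q^-)$ is less than~$1$. Then $F_j>0$, and every ideal
generated by $r$ quadrics in $n$ variables satisfies
\[
h_j\ge(1-\theta^2)F_j.
\]
\end{corollary}

\begin{proof}
Let $\theta_1,\dots,\theta_s\ge0$ be the eigenvalues of $(Q^+)^{-1}Q^-$, and put
$b=b_{0,j}(L^{\rm sp})$, which is positive. Theorem~\ref{thm:homology} and
\eqref{eq:euler} give
\[
b_{1,j}(L^{\rm sp})=b\theta,\qquad F_j=b\prod_l(1-\theta_l).
\]
Thus $0<F_j\le be^{-\theta}\le b(1-\theta+\frac12\theta^2)$. By
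Propositions~\ref{prop:compare} and~\ref{prop:transfer}, we have
$h_j\ge b(1-\theta)$ for general quadrics over $\bC$, and hence for all quadrics
over any field. Since $1-\theta+\frac12\theta^2\ge\frac12$, we get
\[
\frac{h_j}{F_j}\ge\frac{1-\theta}{1-\theta+\frac12\theta^2}\ge1-\theta^2.
\qedhere
\]
\end{proof}

\section{Estimates}\label{sec:estimates}

\subsection{Krawtchouk polynomials}

For a function $p$ on $\{0,\dots,N\}$, put $\|p\|^2=\sum_xw(x)p(x)^2$, and put
$y=\frac12N-x$. The orthonormal polynomials $p_0,\dots,p_N$ for this norm are
the normalized Krawtchouk polynomials. They satisfy (see \cite[Chapter~5]{ms})
\begin{equation}\label{eq:jacobi}
yp_l=a_{l+1}p_{l+1}+a_lp_{l-1},\qquad a_l=\tfrac12\sqrt{l(N+1-l)}.
\end{equation}
Fix an integer $0\le j<\tau$, and let $\Gamma$ be as in Theorem~\ref{thm:hilb}.
Since $\frac14N^2=rs+\frac14n^2$, we have
\begin{equation}\label{eq:gamma}
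\Gamma=(\tfrac12N-j)^2-rs=(\tau-j)(\tau-j+2\sqrt{rs}),
\qquad 0<\Gamma\le\tfrac14N^2.
\end{equation}

\begin{lemma}\label{lem:tail}
For every $p\in\cP$, we have
\[
\sum_{0\le x\le j}w(x)p(x)^2\le2\exp(-\Gamma^2/N^3)\,\|p\|^2.
\]
\end{lemma}

\begin{proof}
Put $m=\lfloor\Gamma/2N\rfloor$. We claim that
$\|y^mp\|^2\le(rs+mN)^m\|p\|^2$. This is clear if $m=0$. Otherwise, for
$l\le s+m-1$ we have
\[
4a_l^2=s(r+1)+(l-s)(n+1)-(l-s)^2\le rs+s+(m-1)(n+1)\le rs+mN.
\]
By \eqref{eq:jacobi}, multiplication by $y$ on polynomials of degree at most
$s+m-2$ is a sum of two weighted shifts whose weights are among these $a_l$. Its
norm is therefore at most $\sqrt{rs+mN}$. The claim follows by applying this $m$
times.

Put $v=\frac12N-j$. Then $y\ge v>0$ for $x\le j$, and
$rs+mN\le v^2-\frac12\Gamma$ by \eqref{eq:gamma}. Using $v\le\frac12N$, we get
\[
\sum_{0\le x\le j}w(x)p(x)^2\le v^{-2m}\|y^mp\|^2
\le\Bigl(1-\frac{\Gamma}{2v^2}\Bigr)^m\|p\|^2
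\le\exp(-2m\Gamma/N^2)\,\|p\|^2.
\]
Finally, $2m\Gamma/N^2\ge\Gamma^2/N^3-2\Gamma/N^2\ge\Gamma^2/N^3-\frac12$, and
$e^{1/2}<2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hilb}}

Put $\eta=2\exp(-\Gamma^2/N^3)=2\epsilon/N^2$. Since $\epsilon<1$ and $N\ge3$,
we have $\eta<\frac12$. By Lemma~\ref{lem:tail},
\[
Q^+(p)\ge(1-\eta)\|p\|^2\ge\tfrac12\|p\|^2,\qquad Q^-(p)\le j\eta\|p\|^2
\]
for all $p\in\cP$. So $Q^+$ is positive definite, and each of the $s$
eigenvalues of $(Q^+)^{-1}Q^-$ is at most $2j\eta$. Both $s$ and $j$ are at most
$\frac12N$, so $\theta\le2sj\eta\le\epsilon$. The theorem now follows from
Corollary~\ref{cor:trace}. \qed

\subsection{Proof of Theorem~\ref{thm:reg}}

Suppose that $D<\tau$. The algebra $(S/I)^{\otimes m}$ is the quotient of a
polynomial ring in $mn$ variables by $mr$ quadrics, and it vanishes in degree
$j=mD+1$. For this algebra, $N$ and $\tau$ are replaced by $mN$ and $m\tau$. If
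$m$ is large, then $j<m\tau$, and by \eqref{eq:gamma} the value of $\Gamma$ is
\[
m^2(\tau-D)(\tau-D+2\sqrt{rs})+O(m).
\]
So $\epsilon\to0$ as $m\to\infty$. Theorem~\ref{thm:hilb} then shows that the
algebra is non-zero in degree $j$, a contradiction. \qed

\subsection{Consequences}

\begin{corollary}\label{cor:range}
Fix $\alpha>1$. There are constants $C,\delta>0$ with the following properties,
for ideals generated by $r$ quadrics in $n$ variables over any field.
\begin{enumerate}
\item[(a)] If $r=\lfloor\alpha n\rfloor$, then $h_j\ge(1-o(1))F_j$ as
$n\to\infty$, uniformly for $j\le j_0-C\sqrt{n\log n}$.
\item[(b)] If $n<r\le\alpha n$, then $h_j\ge F_j$ for all $j\le\delta n$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) By \eqref{eq:gamma}, we have $\Gamma^2/N^3\ge c(\tau-j)^2/n$ for $j<\tau$
and large $n$, where $c>0$ depends only on $\alpha$. Since
$j_0=\tau+O(n^{1/3})$ by \cite{bfsy}, it follows that $\epsilon\to0$ uniformly
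in the stated range if $C$ is large enough.

(b) Choose $\delta\le1/(16\alpha)$ so that
$\delta\log(2e\alpha/\delta)\le1/(512\alpha^3)$, and let $j\le\delta n$. As
$N\le2\alpha n$, we have $\Gamma\ge n^2/8$. Thus $j<\tau$ and
$\Gamma^2/N^3\ge n/(512\alpha^3)$. Also
\[
|F_j|\le\binom Nj\le(2e\alpha/\delta)^{\delta n}\le\exp(n/(512\alpha^3)).
\]
So there is an $n_0$, depending only on $\alpha$, such that $\epsilon<1$ and
$\epsilon^2F_j<1$ for $n\ge n_0$. Theorem~\ref{thm:hilb} gives $h_j>F_j-1$, and
both $h_j$ and $F_j$ are integers. After decreasing $\delta$ below $1/n_0$, the
only remaining case is $j=0$.
\end{proof}

\begin{corollary}
Given any $r>n$ points in complex projective space of dimension $n-1$, and an
integer $2\le j\le\lceil\tau\rceil$, there is a hypersurface of degree $j$ with
multiplicity at least $j-1$ at each of the points.
\end{corollary}

\begin{proof}
Let $\ell_1,\dots,\ell_r$ be the linear forms dual to the points. By apolarity
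\cite{ei}, the space of equations of such hypersurfaces is dual to
$(S/(\ell_1^2,\dots,\ell_r^2))_j$. This is non-zero by Theorem~\ref{thm:reg}.
\end{proof}

\section{Forms of arbitrary degree}\label{sec:general}

\subsection{Preliminaries}

Let $K$ be an uncountable algebraically closed field of characteristic $p>0$.
For a positive rational number $c$, put $R_c=K[x_1^c,\dots,x_n^c]$, where
$x_i^c$ has degree $c$. Let $R$ be the union of these rings. Every element of
$R$ has a unique $p$th root. For a positive rational number $\lambda$, let
$\sigma_\lambda$ be the automorphism of $R$ that multiplies all exponents by
$\lambda$.

Let $g=(g_1,\dots,g_r)$ be a sequence of homogeneous elements of $R_c$, of
positive degrees $\delta_1,\dots,\delta_r$. For $u>0$, put
\[
\psi_g(u)=\frac{(1-e^{-cu})^n\,H_{R_c/(g)}(e^{-u})}{\prod_i(1-e^{-\delta_iu})}.
\]
This does not depend on $c$, because $R_{c/m}$ is free over $R_c$ on the
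monomials with exponents less than $c$.

\begin{lemma}\label{lem:psi}
We have the following.
\begin{enumerate}
\item[(a)] $\psi_g(u)\ge1$.
\item[(b)] $\psi_{\sigma_\lambda(g)}(u)=\psi_g(\lambda u)$.
\item[(c)] If $\lambda\in\bZ[1/p]$ and $\lambda\ge1$, then
$g^\lambda=(g_1^\lambda,\dots,g_r^\lambda)$ satisfies
$\psi_{g^\lambda}(u)\le\psi_g(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=e^{-u}$. Let $M$ be a graded quotient ring of some $R_c$, and let $q$ be
a homogeneous element of degree $\delta>0$.

(a) We have $H_{M/qM}(t)\ge(1-t^\delta)H_M(t)$. Apply this $r$ times.

(b) This follows from the isomorphism
$\sigma_\lambda\colon R_c\to R_{\lambda c}$.

(c) Write $H_{q^lM/q^{l+1}M}(t)=t^{l\delta}G_l$. Multiplication by $q$ maps each
of these modules onto the next one, so $G_0\ge G_1\ge\cdots$. The quantity
\[
\frac{H_{M/q^bM}(t)}{1-t^{b\delta}}
=\frac1{1-t^\delta}\cdot
\frac{\sum_{l<b}t^{l\delta}G_l}{\sum_{l<b}t^{l\delta}}
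\]
is therefore non-increasing in $b$. Write $\lambda=b/a$, with $a$ a power of
$p$, and replace the $g_i$ by the $g_i^\lambda$ one at a time. At each step, take
$q=g_i^{1/a}$, and let $M$ be the quotient by the other $r-1$ elements.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

The vanishing of $(S/I)_{D+1}$ amounts to the non-vanishing of an integer
polynomial in the coefficients of the generators. If $k$ has characteristic~$0$,
this polynomial remains non-zero modulo some prime. So we may assume that $k=K$.

Let $\cG$ be the set of sequences $g$ in $R$ of degrees $d_1,\dots,d_r$ such that
$R/(g)$ vanishes in all degrees greater than $D+n$. The generators of $I$ form
such a sequence, since $R$ is free over $S$ on monomials of degree less than
$n$. Put
\[
\psi(u)=\inf_{g\in\cG}\psi_g(u).
\]
By Lemma~\ref{lem:psi}(a), we have $1\le\psi(u)<\infty$. Fix $u>0$ and
$\lambda\in\bZ[1/p]$ with $\lambda>1$.

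We first show that $\psi(\lambda u)\le\psi(u)$. Let $g\in\cG$, and put
$g'=\sigma_{1/\lambda}(g^\lambda)$. This sequence again has degrees
$d_1,\dots,d_r$, and Lemma~\ref{lem:psi}(b,c) gives
\[
\psi_{g'}(\lambda u)=\psi_{g^\lambda}(u)\le\psi_g(u).
\]
Let $g''$ be a very general linear combination of $g$ and $g'$. For every $R_c$
containing both sequences, the Hilbert function of $R_c/(g'')$ is at most that
of $R_c/(g)$, and at most that of $R_c/(g')$. Thus $g''\in\cG$ and
$\psi_{g''}(\lambda u)\le\psi_g(u)$, as required.

On the other hand, every $g\in\cG$ satisfies
\[
H_{R_c/(g)}(e^{-\lambda u})\ge e^{-(\lambda-1)u(D+n)}H_{R_c/(g)}(e^{-u}),
\]
because no degree above $D+n$ occurs. Letting $c\to0$ through admissible values,
we get $\psi_g(\lambda u)\ge\kappa\,\psi_g(u)$, where
\[
\kappa=\lambda^ne^{-(\lambda-1)u(D+n)}
\prod_i\frac{1-e^{-d_iu}}{1-e^{-\lambda d_iu}}.
\]
Hence $\kappa\,\psi(u)\le\psi(\lambda u)\le\psi(u)$, and so $\log\kappa\le0$.
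Dividing by $(\lambda-1)u$ and letting $\lambda\to1$ gives
\[
D+n\ge\frac nu-\sum_i\frac{d_i}{e^{d_iu}-1}
\ge\frac n{e^u-1}-\sum_i\frac{d_i}{e^{d_iu}-1}.
\]
The last expression is $tF'(t)/F(t)$ at $t=e^{-u}$. Taking the supremum over $u$
finishes the proof. \qed

\end{document}
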